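\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[leqno]{amsmath}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\setlist{leftmargin=8mm,itemsep=1mm}
\usepackage[a4paper,top=1.25in,bottom=1.25in,right=1in,left=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\mimw}{{\sf mimw}}
\DeclareMathOperator{\lmimw}{{\sf lmimw}}
\DeclareMathOperator{\simw}{{\sf simw}}
\DeclareMathOperator{\opt}{{\sf opt}}
\newcommand{\ta}{\textsf{tree-}\alpha}
\newcommand{\mca}{\mathcal}
\newcounter{tbox}
\newcommand{\sta}[1]{\par\medskip\refstepcounter{tbox}\noindent\parbox{\textwidth}{(\thetbox) \emph{#1}}\par\medskip}

\title{Mim-width without a decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}

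\begin{document}

\begin{abstract}
We prove that mim-width and sim-width cannot be approximated within any function of the optimum: for every $K$, it is {\sf NP}-hard to distinguish graphs of linear mim-width at most $125$ from graphs of sim-width at least $K$. This holds even for graphs excluding a fixed induced path. Unless ${\sf P}={\sf NP}$, it follows that the decompositions required by the known algorithms for bounded mim-width cannot be found in polynomial time, even approximately.

We also prove that for several central problems no decomposition is needed. Given only an $n$-vertex graph of mim-width at most $k$, one can solve \textsc{Maximum Weight Independent Set}, \textsc{Feedback Vertex Set}, \textsc{Odd Cycle Transversal} and, for fixed $q$, \textsc{List $q$-Coloring} in time $n^{O(k)}$.
\end{abstract}

\maketitle

\section{Introduction}

All graphs are finite and simple unless loops are mentioned. A set of vertices is \textit{stable} if no two of its members are adjacent, and a graph is \textit{$H$-free} if it has no induced subgraph isomorphic to $H$. The path on $b$ vertices is denoted by $P_b$. Weights are integers, and stated running times omit a factor polynomial in their bit length.

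The \textit{tree independence number} $\ta(G)$ \cite{DMS,Yolov} is the least $k$ such that $G$ has a tree decomposition in which no bag contains a stable set of size $k+1$. Hajebi and Spirkl \cite{HS} recently determined which classes defined by finitely many excluded induced subgraphs have bounded $\ta$. Such a theorem yields polynomial-time algorithms, notably for \textsc{Maximum Weight Independent Set} (MWIS), for two reasons. First, one can run a dynamic program along the decomposition. Second, one can \emph{find} a decomposition of width $O(k)$ in polynomial time for each fixed $k$ \cite{DFGKM}.

Since $\ta(K_{a,a})=a$, this theory stops at classes that contain all complete bipartite graphs. Its counterpart for such classes is based on induced matchings. A \textit{cut} of $G$ is a partition $(A,B)$ of $V(G)$. The \textit{mim-value} of the cut is the largest $t$ for which there exist $a_1,\ldots,a_t\in A$ and $b_1,\ldots,b_t\in B$ such that $a_i$ is adjacent to $b_j$ exactly when $i=j$. The \textit{sim-value} is defined in the same way, except that $\{a_1,\ldots,a_t\}$ and $\{b_1,\ldots,b_t\}$ must also be stable.

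A \textit{branch decomposition} of $G$ is a tree of maximum degree at most three whose leaves are the vertices of $G$. Each edge of the tree splits the leaves in two, and so defines a cut of $G$. The \textit{mim-width} $\mimw(G)$ \cite{Vatshelle} is the least $k$ such that $G$ has a branch decomposition all of whose cuts have mim-value at most $k$. The \textit{sim-width} $\simw(G)$ \cite{KKST} is obtained by using sim-values instead. The \textit{linear mim-width} $\lmimw(G)$ is the least $k$ such that $V(G)$ has an ordering in which every cut between an initial segment and its complement has mim-value at most $k$. We have
$$\simw(G)\leq \mimw(G)\leq \lmimw(G),$$
and also $\simw(G)\leq \ta(G)$; see \cite{BKR}.

Mim-width is bounded on every class of bounded clique-width, and on interval, permutation and circular-arc graphs \cite{BV}. The first of the two reasons above carries over: a wide range of problems can be solved in time $n^{O(k)}$ \emph{if a branch decomposition of width $k$ is supplied} \cite{BV,BDJ,BTV,JKT}. Whether the second carries over is the main question about mim-width, and it is as old as the parameter (see \cite{BBD,BKR,SV,Vatshelle}):

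\begin{question}\label{q:approx}
Are there functions $f,g$ and an algorithm that, given $k$ and an $n$-vertex graph of mim-width at most $k$, finds in time $O(n^{g(k)})$ a branch decomposition whose cuts have mim-value at most $f(k)$?
\end{question}

A positive answer would also settle the following, which was studied in \cite{BKR}:

\begin{question}\label{q:mwis}
Can MWIS be solved in polynomial time on graphs of bounded mim-width when no decomposition is part of the input?
\end{question}

We answer both questions: the first negatively (unless ${\sf P}={\sf NP}$), and the second positively.

\begin{theorem}\label{thm:hard}
For every integer $K\geq 2$, it is {\sf NP}-hard to distinguish graphs $G$ with $\lmimw(G)\leq 125$ from graphs $G$ with $\simw(G)\geq K$. This remains true for $P_{2503}$-free graphs.
\end{theorem}

\begin{corollary}\label{cor:approx}
Unless ${\sf P}={\sf NP}$, the answer to Question~\ref{q:approx} is no, and the same holds for linear mim-width and for sim-width.
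\end{corollary}

Recall that a graph is \textit{$d$-degenerate} if each of its non-null subgraphs has a vertex of degree at most $d$; the $1$-degenerate graphs are the forests.

\begin{theorem}\label{thm:alg}
Let $d,q\geq 1$ be fixed. Given $k\geq 1$ and an $n$-vertex graph $G$ with $\mimw(G)\leq k$, but no decomposition, each of the following can be found in time $n^{O(k)}$:
\begin{enumerate}[{\rm (a)}]
\item a maximum weight stable set, and more generally a maximum weight $q$-colorable induced subgraph;
\item a minimum cost list homomorphism from $G$ to a given $q$-vertex graph (loops allowed), if one exists;
\item a maximum weight $d$-degenerate induced subgraph.
\end{enumerate}
\end{theorem}

This covers the weighted versions of \textsc{Odd Cycle Transversal} and \textsc{Feedback Vertex Set}, as well as \textsc{List $q$-Coloring}. To our knowledge, the strongest earlier results on the two questions are these:

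\begin{itemize}
\item Computing mim-width is {\sf W[1]}-hard, and admits no polynomial-time constant-factor approximation unless ${\sf NP}={\sf ZPP}$ \cite{SV}. Both statements concern graphs of unbounded width.
\item It is {\sf NP}-hard to distinguish $\lmimw(G)\leq 1211$ from $\simw(G)\geq 1216$ \cite{BBD}. This excludes exact algorithms for fixed $k$, but leaves room even for a $2$-approximation.
\item Without a decomposition, a largest stable set can be found in quasi-polynomial time in graphs of bounded sim-width, and hence in graphs of bounded mim-width \cite{BKR}.
\end{itemize}

Theorem~\ref{thm:hard} also shows how much depends on the complete bipartite graph in \cite{HS}. By the main theorem there, graphs that are both $P_b$-free and $K_{a,a}$-free have bounded $\ta$, and hence bounded sim-width. If only the path is excluded, then small and large width cannot even be told apart efficiently.

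By Ramsey's theorem, the mim-value of a cut is bounded in terms of its sim-value and the clique number of the graph \cite{KKST}. Theorem~\ref{thm:alg} therefore extends to graphs of bounded sim-width and bounded clique number. In particular, \textsc{List $q$-Coloring} needs no decomposition on graphs of bounded sim-width, since graphs containing $K_{q+1}$ can be rejected at once. Two cases are beyond our method: MWIS for bounded sim-width in general, and covering problems such as \textsc{Dominating Set} for bounded mim-width.
\medskip

Section~\ref{sec:prelim} collects notation and two standard lemmas. Section~\ref{sec:steps} derives each main theorem from two intermediate results. Those behind Theorem~\ref{thm:hard} are proved in Sections~\ref{sec:systems} and \ref{sec:graph}, and those behind Theorem~\ref{thm:alg} in Sections~\ref{sec:merge} and \ref{sec:guards}.

\section{Preliminaries}\label{sec:prelim}

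We use the following conventions.

\begin{itemize}
\item For a positive integer $n$, we put $[n]=\{1,\ldots,n\}$.
\item An edge \textit{crosses} a cut $(A,B)$ if it has one end in $A$ and the other in $B$. A set of vertices is \textit{split} by the cut if it meets both $A$ and $B$.
\item To say that it is {\sf NP}-hard to distinguish one kind of instance from another means that there is a deterministic polynomial-time reduction from \textsc{Sat} sending satisfiable formulas to the first kind and unsatisfiable formulas to the second.
\end{itemize}

\begin{lemma}\label{lem:balanced}
Let $F\subseteq V(G)$ with $|F|\geq 2$. Then every branch decomposition of $G$ has a cut with at least $|F|/3$ members of $F$ on each side.
\end{lemma}

\begin{proof}
Otherwise, direct each edge of the tree away from a side with fewer than $|F|/3$ members of $F$. Some node has no outgoing edge. If this node is not a leaf, then $|F|<3\cdot |F|/3$. If it is a leaf, then $|F|<|F|/3+1$. Both are impossible.
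\end{proof}

\begin{lemma}[Belmonte and Vatshelle \cite{BV}]\label{lem:cover}
Let $(A,B)$ be a cut of mim-value at most $k$, and let $Y\subseteq A$. Then there exists $C\subseteq Y$ with $|C|\leq k$ such that every vertex of $B$ with a neighbor in $Y$ has a neighbor in $C$.
\end{lemma}

\begin{proof}
Take $C\subseteq Y$ minimal with the last property. Each member of $C$ has a neighbor in $B$ that is adjacent to no other member of $C$, so the mim-value is at least $|C|$.
\end{proof}

We call such a set $C$ a \textit{cover of $Y$}. Covers of subsets of $B$ are defined symmetrically.

\section{Clashes and guards}\label{sec:steps}

We start with the notion behind Theorem~\ref{thm:hard}. Let $K\geq 2$, $r\geq 48K$, $s\geq 8K$ and $\sigma\geq 3$ be integers. The elements of $[r]\times [s]$ are called \textit{cells}, and the two coordinates of a cell are its \textit{row} and its \textit{column}. A \textit{$K$-system} consists of $r,s,\sigma$ and a set of \textit{clashes}, subject to the following conditions:

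\begin{itemize}
\item Each clash is a set of $K$ pairs $(z,\ell)$, where $z$ is a cell and $\ell\in [\sigma]$. The $K$ cells that it \textit{involves} lie in distinct rows and in distinct columns.
\item The \textit{incidence graph}, in which each clash is joined to the cells it involves, has no cycle of length at most eight.
\end{itemize}

An \textit{assignment} is a function from a set of cells to $[\sigma]$, regarded as a set of pairs $(z,\ell)$. A $K$-system is \textit{good} if some assignment defined on all cells has at most one pair in common with each clash. It is \textit{bad} if, for all $R\subseteq [r]$ and $C\subseteq [s]$ with $|R|\geq r/4$ and $|C|\geq s/4$, every assignment defined on $R\times C$ contains a whole clash.

Theorem~\ref{thm:hard} is the composition of two reductions:

\begin{theorem}\label{thm:systems}
For every $K\geq 2$, it is {\sf NP}-hard to distinguish good $K$-systems from bad ones, where $r,s,\sigma$ are written in unary.
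\end{theorem}

\begin{theorem}\label{thm:graph}
From a $K$-system one can construct, in polynomial time, a $P_{2503}$-free graph $G$ such that $\lmimw(G)\leq 125$ if the system is good, and $\simw(G)\geq K$ if the system is bad.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:hard} and Corollary~\ref{cor:approx}]
The theorem follows directly from Theorems~\ref{thm:systems} and \ref{thm:graph}. For the corollary, suppose that an algorithm as in Question~\ref{q:approx} exists for one of the three parameters, and let $K=\max\{2,f(125)+1\}$. Given $G$, run the algorithm with $k=125$ until its time bound expires. Accept if it has returned a decomposition whose cuts all have sim-value less than $K$; this can be checked in time $n^{O(K)}$. We accept whenever $\lmimw(G)\leq 125$, and never when $\simw(G)\geq K$. Hence ${\sf P}={\sf NP}$.
\end{proof}

We turn to Theorem~\ref{thm:alg}. A \textit{labeling problem} $\Pi$ on a graph $G$ consists of:

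\begin{itemize}
\item for each $v\in V(G)$, a finite set $L(v)$ of \textit{labels}, including the \textit{blank} label $\bot$;
\item a weight $w(v,\lambda)$ for each $v\in V(G)$ and $\lambda\in L(v)$, with $w(v,\bot)=0$; and
\item for each edge $uv$, a set of \textit{forbidden} ways to give non-blank labels to $u$ and $v$.
\end{itemize}

The \textit{size} of $\Pi$ is $\sum_v|L(v)|$. A \textit{labeling} is a function $Z$ on $V(G)$ with $Z(v)\in L(v)$ for all $v$. It is \textit{valid} if no edge receives a forbidden pair of labels, and its \textit{weight} is $\sum_v w(v,Z(v))$.

Let $Z$ be a valid labeling and let $(A,B)$ be a cut. A set $S\subseteq V(G)$ is a \textit{guard for $Z$ across $(A,B)$} if the following holds for every valid labeling $X$ that agrees with $Z$ on $S$: there is no crossing edge $uv$ (with $u$ on either side) for which $X(u)$ and $Z(v)$ form a forbidden pair. Thus taking $X$ on either side of the cut and $Z$ on the other gives a valid labeling. We say that $\Pi$ is \textit{$c$-guarded} if $G$ has a branch decomposition such that every valid labeling has a guard of size at most $c$ across each of its cuts.

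The useful feature of a guard is that ``agree with $Z$ on $S$'' is a constraint that makes no reference to the cut. An algorithm can therefore impose it without knowing $A$ or $B$.

\begin{theorem}\label{thm:merge}
Given $c\geq 1$ and a $c$-guarded labeling problem of size $M\geq 2$, but no decomposition, one can find a valid labeling of maximum weight in time $M^{O(c)}$.
\end{theorem}

We need two kinds of labeling problems. A problem is \textit{$q$-uniform} if all non-blank labels belong to $[q]$ and there is a single symmetric relation on $[q]$ that specifies the forbidden pairs on every edge. A problem is \textit{$d$-sparse} if each non-blank label of a vertex $v$ \textit{names} at most $d$ neighbors of $v$, and a pair of non-blank labels on an edge is forbidden whenever neither label names the other end of the edge. Further pairs may be forbidden as well.

\begin{theorem}\label{thm:guards}
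Let $\mimw(G)\leq k$. Then every $q$-uniform labeling problem on $G$ is $2qk$-guarded, and every $d$-sparse labeling problem on $G$ is $2(d+1)^2k$-guarded.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
By Theorems~\ref{thm:merge} and \ref{thm:guards}, it is enough to express each task as a $q$-uniform or $d$-sparse labeling problem of size polynomial in $n$.

For (a), let $L(v)=[q]\cup\{\bot\}$, give every non-blank label of $v$ the weight of $v$, and forbid equal labels on every edge.

For (b), let the target graph have vertex set $[q]$, let $L(v)$ consist of $\bot$ and the list of $v$, and forbid the pairs that are not edges or loops of the target. Give the label $i$ of $v$ the weight $\Omega-\mathrm{cost}(v,i)$, where $\Omega$ exceeds twice the sum of the absolute values of all costs. If a list homomorphism exists, then a heaviest valid labeling uses no blank label, and it is a list homomorphism of minimum cost.

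For (c), the non-blank labels of $v$ are the pairs $(h,N)$, where $h\in [n]$ and $N$ is a set of at most $d$ neighbors of $v$. Such a label names the members of $N$, and has the weight of $v$. Allow $(h,N)$ on $u$ together with $(h',N')$ on a neighbor $v$ exactly when either $h>h'$ and $v\in N$, or $h'>h$ and $u\in N'$. In a valid labeling, consider any non-empty set of non-blank vertices. A member with the largest value of $h$ has at most $d$ neighbors in the set, so the non-blank vertices induce a $d$-degenerate graph. Conversely, the vertices of a $d$-degenerate induced subgraph can be ordered so that each has at most $d$ earlier neighbors. Labeling each by its position and its set of earlier neighbors, and all other vertices by $\bot$, gives a valid labeling.
\end{proof}

\section{Systems of clashes with no short cycles}\label{sec:systems}

This section proves Theorem~\ref{thm:systems} by a reduction from \textsc{Label Cover}. An instance of that problem consists of a bipartite graph with sides $V,U$ and edge set $E\neq\varnothing$, together with a map $\pi_{vu}:[\sigma]\to [\sigma]$ for each edge $vu$ with $v\in V$. A function $\lambda:V\cup U\to [\sigma]$ \textit{satisfies} $vu$ if $\pi_{vu}(\lambda(v))=\lambda(u)$. We use the standard consequence of the PCP theorem and parallel repetition:

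\begin{theorem}[Arora et al.\ \cite{ALMSS}, Raz \cite{Raz}; see Feige \cite{Feige}]\label{thm:lc}
For every $\delta>0$, there are integers $\sigma\geq 3$ and $D\geq 1$ with the following property. Among instances of maximum degree at most $D$ in which all vertices of $V$ have the same degree, it is {\sf NP}-hard to distinguish those in which some function satisfies every edge from those in which no function satisfies more than $\delta|E|$ edges.
\end{theorem}

Short cycles will be removed with the next lemma. Its proof is the deletion argument of Erd\H{o}s and Hajnal \cite{EH}, and its use here follows the passage to constraint satisfaction instances of large girth by Feder and Vardi \cite{FV}.

\begin{lemma}\label{lem:sparse}
For all integers $K\geq 2$ and $T\geq 1$ and every $\gamma\in (0,1]$, there exist $s\geq 8K$ and sets $Q_1,\ldots,Q_T\subseteq [s]^K$, each consisting of tuples with distinct entries, such that:
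\begin{enumerate}[{\rm (a)}]
\item $Q_\tau\cap (S_1\times\cdots\times S_K)\neq\varnothing$ for every $\tau\in [T]$ and all $S_1,\ldots,S_K\subseteq [s]$ of size at least $\gamma s$; and
\item the bipartite graph $I$ that joins each pair $(\tau,q)$ with $q\in Q_\tau$ to the entries of $q$ has no cycle of length at most eight.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s$ be large; implied constants depend on $K,T,\gamma$. For each $\tau$, put each tuple with distinct entries into $Q_\tau$ with probability $p=s^{1.1-K}$, all choices being independent.

Fix $\tau$ and $S_1,\ldots,S_K$ as in (a). The expected size of the intersection in (a) is at least $\mu=(\gamma s-K)^Kp=\Omega(s^{1.1})$. By Chernoff's bound, its size is less than $\mu/2$ with probability at most $e^{-\mu/8}$. There are at most $T2^{Ks}$ choices of $\tau,S_1,\ldots,S_K$. So with probability $1-o(1)$, all these intersections have size at least $\mu/2$.

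A cycle of length $2h$ in $I$ uses $h$ elements of $[s]$ and $h$ distinct pairs $(\tau,q)$, and each of these tuples $q$ has two of the $h$ elements among its entries. The expected number of such cycles is therefore at most
$$s^h\left(TK^2s^{K-2}\right)^hp^h=O(s^{h/10}).$$
By Markov's inequality, with probability at least $1/2$ there are only $O(s^{0.4})$ cycles of length at most eight.

Fix an outcome with both properties, and delete one pair $(\tau,q)$ from each short cycle. Then (b) holds. So does (a), because fewer than $\mu/2$ tuples were deleted.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:systems}]
Let $\sigma,D$ be given by Theorem~\ref{thm:lc} for $\delta=1/(4K)$. Let
$$T=K(D\sigma)^K\quad\text{and}\quad \gamma=1/(4\sigma),$$
and let $s,Q_1,\ldots,Q_T$ be given by Lemma~\ref{lem:sparse}. All of these depend only on $K$.

Consider an instance as in Theorem~\ref{thm:lc}. By taking disjoint copies of it, we may assume that $V=[r]$ with $r\geq 48K$. A \textit{conflict} is a sequence
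$$((v_1,\ell_1),\ldots,(v_K,\ell_K))$$
with $v_1<\cdots<v_K$ in $V$ and $\ell_1,\ldots,\ell_K\in [\sigma]$, such that $v_1,\ldots,v_K$ have a common neighbor $u$ for which the $K$ values $\pi_{v_iu}(\ell_i)$ are distinct. Each $v\in V$ occurs in at most $(D\sigma)^K$ conflicts. We can therefore greedily give each conflict $\kappa$ a color $\tau(\kappa)\in [T]$, so that distinct conflicts with a vertex of $V$ in common receive distinct colors.

For each conflict $\kappa=((v_1,\ell_1),\ldots,(v_K,\ell_K))$ and each $q=(q_1,\ldots,q_K)\in Q_{\tau(\kappa)}$, create the clash
$$E_{\kappa,q}=\{((v_i,q_i),\ell_i):i\in [K]\}.$$
This takes polynomial time, and the clash determines $\kappa$ and $q$.

\sta{\label{st:issystem}These clashes form a $K$-system.}

The cells of $E_{\kappa,q}$ lie in distinct rows and distinct columns. Map the incidence graph to the graph $I$ of Lemma~\ref{lem:sparse} by sending a cell $(v,j)$ to $j$ and a clash $E_{\kappa,q}$ to $(\tau(\kappa),q)$. This map preserves adjacency. It is injective on the neighbors of a clash, since $q$ has distinct entries. It is also injective on the neighbors of a cell $(v,j)$, since the conflicts in which $v$ occurs have distinct colors. Thus a cycle is mapped to a closed walk that never immediately reverses a step, and such a walk contains a cycle of no greater length. Now \eqref{st:issystem} follows from Lemma~\ref{lem:sparse}(b).

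\sta{\label{st:good}If some function $\lambda$ satisfies every edge, then the system is good.}

Assign $\lambda(v)$ to every cell in row $v$. Suppose that two pairs of a clash $E_{\kappa,q}$ belong to this assignment. Then $\ell_i=\lambda(v_i)$ and $\ell_j=\lambda(v_j)$ for some $i\neq j$. For every common neighbor $u$ of $v_i$ and $v_j$, we get $\pi_{v_iu}(\ell_i)=\lambda(u)=\pi_{v_ju}(\ell_j)$. This contradicts the definition of a conflict, and \eqref{st:good} follows.

\sta{\label{st:bad}If no function satisfies more than $\delta|E|$ edges, then the system is bad.}

Consider an assignment on $R\times C$, where $|R|\geq r/4$ and $|C|\geq s/4$. For $v\in R$, let $\lambda(v)$ be a value that occurs most often in row $v$, and let $S_v\subseteq C$ be the set of columns in which it occurs there. Then $|S_v|\geq \gamma s$.

Suppose that for each $u\in U$, the expression $\pi_{vu}(\lambda(v))$ takes at most $K-1$ values as $v$ ranges over the neighbors of $u$ in $R$. Let $\lambda(u)$ be a most frequent one, and extend $\lambda$ arbitrarily to the remaining vertices. At least $|E|/4$ edges have an end in $R$, and $\lambda$ satisfies at least a $1/(K-1)$ fraction of them. That is more than $\delta|E|$ edges, a contradiction.

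Hence there is a conflict $\kappa=((v_1,\lambda(v_1)),\ldots,(v_K,\lambda(v_K)))$ with $v_1,\ldots,v_K\in R$. By Lemma~\ref{lem:sparse}(a), some $q\in Q_{\tau(\kappa)}$ lies in $S_{v_1}\times\cdots\times S_{v_K}$. The assignment then contains $E_{\kappa,q}$, which gives \eqref{st:bad}.
\medskip

Statements \eqref{st:issystem}, \eqref{st:good} and \eqref{st:bad} together establish Theorem~\ref{thm:systems}.
\end{proof}

\section{Turning assignments into cuts}\label{sec:graph}

We now prove Theorem~\ref{thm:graph}. Each cell is represented by a path, and cutting that path at its $\ell$th edge represents the value $\ell$. The paths are tied together so that every decomposition must cut many of them at once. Further edges are then added to destroy all large induced matchings except those we wish to detect. This last device is due to Bergougnoux, Bonnet and Duron \cite{BBD}. Here the absence of short cycles is what allows an edge to take part in arbitrarily many clashes.

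\begin{proof}[Proof of Theorem~\ref{thm:graph}]
We first build an auxiliary graph $\Gamma$. It has a vertex $p(z,i)$ for each cell $z$ and each $i\in \{0,\ldots,\sigma\}$, and it is the union of the following paths:

\begin{itemize}
\item for each cell $z$, the \textit{strand} $p(z,0),p(z,1),\ldots,p(z,\sigma)$;
\item for each $v\in [r]$, the \textit{row path} $p((v,1),0),\ldots,p((v,s),0)$;
\item for each $j\in [s]$, the \textit{column path} $p((1,j),\sigma),\ldots,p((r,j),\sigma)$.
\end{itemize}

Write $e(z,\ell)$ for the edge between $p(z,\ell-1)$ and $p(z,\ell)$. The row and column paths are pairwise disjoint, and their edges are called \textit{frame edges}. The \textit{type} of a vertex on a row or column path is its position along that path modulo $4$. All other vertices have type $*$, so there are five types in all.

Next we define sets of vertices called \textit{zones}. For each residue $i$ modulo $4$, the vertices of types $i$ and $i+1$ form a \textit{frame zone}. For each clash $E$, the $2K$ ends of the edges $e(z,\ell)$ with $(z,\ell)\in E$ form a \textit{clash zone}, denoted by $W_E$.

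Let $G$ be the graph on $V(\Gamma)$ in which two distinct vertices are adjacent if they are adjacent in $\Gamma$, or if no zone contains both. Thus $G$ and $\Gamma$ induce the same graph on every zone.

\sta{\label{st:zones}Every zone induces a graph of maximum degree at most one. The edges inside a frame zone are frame edges, and the edges inside $W_E$ are the $K$ edges $e(z,\ell)$ with $(z,\ell)\in E$.}

Every edge of a strand has an end of type $*$, so it lies in no frame zone. The two neighbors of a vertex along a row or column path have types differing by $2$, so no frame zone contains both. A frame edge joins the strands of two cells in a common row or column, so it lies in no clash zone. This gives \eqref{st:zones}.

\sta{\label{st:girth}Let $2\leq h\leq 4$, let $z_1,\ldots,z_h$ be distinct cells, and let $E_1,\ldots,E_h$ be clashes such that $E_i$ involves $z_i$ and $z_{i+1}$, with indices taken cyclically. Then $E_1=\cdots=E_h$.}

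The walk $E_1,z_2,E_2,\ldots,z_h,E_h$ in the incidence graph has length at most six and avoids $z_1$. Both of its ends are adjacent to $z_1$. If $E_1\neq E_h$, we obtain a cycle of length at most eight. So $E_1=E_h$, and \eqref{st:girth} follows by cyclic symmetry.

\sta{\label{st:crown}Let $a_1,\ldots,a_6,b_1,\ldots,b_6$ be distinct vertices such that $a_i$ is adjacent to $b_j$ in $G$ exactly when $i=j$. Assume that all the $a_i$ have the same type, and that all the $b_i$ have the same type. Then some zone contains all twelve vertices.}

Membership in a frame zone depends only on the type. We may therefore assume that no frame zone contains both an $a_i$ and a $b_j$. Let $i\neq j$. Since $a_i$ and $b_j$ are nonadjacent, they lie in a clash zone $W_{E(i,j)}$. A clash zone meets each strand in two adjacent vertices or not at all, so $a_i$ and $b_j$ lie on different strands. By \eqref{st:girth} with $h=2$, the clash $E(i,j)$ is the only one that involves the cells of these two strands.

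It follows that no three of the $a_i$ lie on the same strand. Otherwise, choosing $j$ different from their three indices, we would find all three in one clash zone. Likewise, no three of the $b_j$ lie on the same strand.

We also have the following rule. Suppose that $i,i',j$ are distinct, that $a_i$ and $a_{i'}$ lie on different strands, and that a clash $E$ involves the cells of both strands. Then $E(i,j)=E$ by \eqref{st:girth} with $h=3$, and so $b_j\in W_E$. The same rule holds with the roles of $a$ and $b$ exchanged.

After renumbering, we may assume that $a_1$ and $a_2$ lie on different strands. Two of $b_3,b_4,b_5$ also lie on different strands. Applying \eqref{st:girth} with $h=4$ to these four strands gives a clash $E$ that involves the cells of $a_1$ and $a_2$. By the rule, $b_3,b_4,b_5,b_6\in W_E$. For each $i\in [6]$, at least three of these four vertices have index different from $i$, and two of those lie on different strands. So the rule gives $a_i\in W_E$. Finally, two of $a_3,a_4,a_5$ lie on different strands, and the rule gives $b_1,b_2\in W_E$. This establishes \eqref{st:crown}.

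\sta{\label{st:yes}If the system is good, then $\lmimw(G)\leq 125$.}

Let $\lambda$ be an assignment on all cells with at most one pair in common with each clash. We order $V(G)$ in two phases. In the first phase, go through the cells row by row, in increasing order within each row, and for each cell $z$ list
$$p(z,0),\ldots,p(z,\lambda(z)-1).$$
In the second phase, go through the cells column by column, in increasing order within each column, and for each cell $z$ list
$$p(z,\lambda(z)),\ldots,p(z,\sigma).$$

Let $(A,B)$ be a cut in which $A$ is an initial segment. The row and column paths are listed one after another, each from one end to the other. So at most one frame edge crosses the cut. Each strand is also listed from one end to the other, and so has at most one crossing edge. For every cell $z$, except possibly the one being listed at the point of the cut, this edge can only be $e(z,\lambda(z))$. By \eqref{st:zones} and the choice of $\lambda$, every zone therefore contains at most two crossing edges.

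Suppose that $(A,B)$ has mim-value at least $126$. There are $25$ pairs of types, so six of the corresponding pairs $(a_i,b_i)$ have the same pair of types. By \eqref{st:crown}, some zone contains six crossing edges. This contradiction gives \eqref{st:yes}.

\sta{\label{st:no}If the system is bad, then $\simw(G)\geq K$.}

Consider any branch decomposition of $G$. By Lemma~\ref{lem:balanced}, it has a cut $(A,B)$ with at least $rs/3$ vertices of the row paths on each side. By \eqref{st:zones}, it is enough to find a zone that contains $K$ crossing edges.

Every frame edge lies in one of the four frame zones. So we may assume that fewer than $4K$ frame edges cross, and hence that fewer than $4K$ row and column paths are split. Each side then contains at least $r/3-4K\geq r/4$ whole row paths. Moreover, at least $s-4K\geq s/2$ column paths are not split, so one side, say $B$, contains at least $s/4$ whole column paths.

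Let $R$ be the set of rows whose paths lie in $A$, and let $C$ be the set of columns whose paths lie in $B$. For each $z\in R\times C$, the strand of $z$ starts in $A$ and ends in $B$. Choose $\lambda(z)$ so that $e(z,\lambda(z))$ crosses. Since the system is bad, the assignment $\lambda$ contains a clash $E$. All $K$ edges inside $W_E$ cross the cut, and \eqref{st:no} follows.

\sta{\label{st:path}$G$ is $P_{2503}$-free.}

An induced $P_{2503}$ contains $626$ disjoint three-vertex paths with no edges between them. There are $125$ triples of types, so six of these paths, say $x_iy_iz_i$ for $i\in [6]$, have the same triple of types. Apply \eqref{st:crown} to the pairs $(x_i,y_i)$, and again to the pairs $(z_i,y_i)$. Each of $x_1y_1$ and $y_1z_1$ lies in a zone, and so both are edges of $\Gamma$. Since $x_1$ and $z_1$ are nonadjacent in $G$, some zone contains both of them.

This is not a frame zone. Indeed, if both edges are frame edges, then the types of $x_1$ and $z_1$ differ by $2$; otherwise, since $\sigma\geq 3$, one of $x_1,z_1$ has type $*$. Nor is it a clash zone, because $x_1$ and $z_1$ either are nonadjacent vertices of one strand, or lie on the strands of two distinct cells in a common row or column. This contradiction gives \eqref{st:path}.
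\medskip

The graph $G$ can be built in polynomial time, so Theorem~\ref{thm:graph} follows from \eqref{st:yes}, \eqref{st:no} and \eqref{st:path}.
\end{proof}

\section{Merging two optimal labelings}\label{sec:merge}

This section proves Theorem~\ref{thm:merge}. As in iterative compression \cite{RSV}, the vertices are introduced one at a time. We maintain an optimal solution for every way of prescribing at most $3c$ labels. Introducing a vertex calls for one more prescribed label, and we show that each such optimum can be recovered from two that are already known. Merging two stable sets optimally, by solving a bipartite problem, has been used as a heuristic by Aggarwal, Orlin and Tai \cite{AOT}.

Fix a $c$-guarded labeling problem of size $M$ on a graph $G$ with vertices $v_1,\ldots,v_n$. Let $V_t=\{v_1,\ldots,v_t\}$, with $V_0=\varnothing$. Number the pairs $(v,\lambda)$ with $\lambda\neq\bot$, and replace the weight $w$ of the $i$th pair by $2^Mw+2^{i-1}$. Distinct labelings now have distinct weights, and the heaviest valid labeling is also optimal for the original weights.

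A \textit{request} is a function $\varphi$ that assigns labels to the members of a set $F\subseteq V(G)$, with no forbidden pair on any edge inside $F$. Its \textit{order} is $|F|$. A \textit{$t$-extension} of $\varphi$ is a valid labeling that agrees with $\varphi$ on $F$ and is blank outside $V_t\cup F$. One always exists, since we may leave every vertex outside $F$ blank. Let $\opt_t(\varphi)$ denote the heaviest $t$-extension of $\varphi$.

\begin{lemma}\label{lem:two}
Let $\varphi$ be a request of order $3c+1$, let $0\leq t\leq n$, and let $Z=\opt_t(\varphi)$. Then there are requests $\varphi_1,\varphi_2$ of order at most $3c$ such that $Z$ agrees at every vertex with $\opt_t(\varphi_1)$ or with $\opt_t(\varphi_2)$.
\end{lemma}

\begin{proof}
Let $F$ be the domain of $\varphi$. Apply Lemma~\ref{lem:balanced} to a branch decomposition witnessing that the problem is $c$-guarded. We obtain a cut $(A,B)$ with at least $c+1$ members of $F$ on each side, and hence at most $2c$ on each side. Let $S$ be a guard for $Z$ across $(A,B)$ with $|S|\leq c$. Let $\varphi_1$ and $\varphi_2$ be the restrictions of $Z$ to
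$$F_1=(F\cap A)\cup S\quad\text{and}\quad F_2=(F\cap B)\cup S,$$
respectively. Both are requests of order at most $3c$. By symmetry, it is enough to show that $X=\opt_t(\varphi_1)$ agrees with $Z$ on $A$.

Let $Z'$ agree with $X$ on $A$ and with $Z$ on $B$. Let $X'$ agree with $Z$ on $A$ and with $X$ on $B$. Since $X$ agrees with $Z$ on the guard $S$, both $Z'$ and $X'$ are valid.

\sta{\label{st:exchange}$Z'$ is a $t$-extension of $\varphi$, and $X'$ is a $t$-extension of $\varphi_1$.}

As $X$ and $Z$ agree on $F_1\supseteq F\cap A$, the labeling $Z'$ agrees with $\varphi$ on $F$, and $X'$ agrees with $\varphi_1$ on $F_1$.

Let $v\notin V_t\cup F$. Then $Z(v)=\bot$. If $v\in S$, then $X(v)=Z(v)=\bot$. If $v\notin S$, then $v\notin V_t\cup F_1$, and again $X(v)=\bot$. So $Z'(v)=\bot$.

Now let $v\notin V_t\cup F_1$. If $v\in B$, then $X'(v)=X(v)=\bot$. If $v\in A$, then $v\notin V_t\cup F$, and so $X'(v)=Z(v)=\bot$. This establishes \eqref{st:exchange}.
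\medskip

By \eqref{st:exchange}, $Z'$ is no heavier than $Z$, and $X'$ is no heavier than $X$. But the weights of $Z'$ and $X'$ have the same sum as those of $Z$ and $X$. So $Z'$ and $Z$ have equal weight, and therefore $Z'=Z$. That is, $X$ agrees with $Z$ on $A$.
\end{proof}

\begin{lemma}\label{lem:bipartite}
Let $X_1,X_2$ be valid labelings, let $\varphi$ be a request with domain $F$, and let $0\leq t\leq n$. In polynomial time one can find the heaviest $t$-extension $Y$ of $\varphi$ such that $Y(v)\in\{\bot,X_1(v),X_2(v)\}$ for all $v\notin F$.
\end{lemma}

\begin{proof}
Define a graph $J$ as follows. Its vertices are the pairs $(v,\lambda)$ such that $v\in V_t\setminus F$, the label $\lambda\in \{X_1(v),X_2(v)\}$ is not blank, and giving $v$ the label $\lambda$ creates no forbidden pair with $\varphi$. Two distinct pairs $(u,\lambda)$ and $(v,\mu)$ are adjacent in $J$ if $u=v$, or if $uv$ is an edge on which these labels are forbidden.

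The labelings $Y$ under consideration correspond to the stable sets of $J$, and the weights agree up to an additive constant. The pairs with $\lambda=X_1(v)$ form a stable set of $J$, and so do the pairs with $\lambda=X_2(v)$. Hence $J$ is bipartite, and a heaviest stable set of $J$ can be found by a minimum cut computation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:merge}]
For $t=0,\ldots,n$, we compute a table containing $\opt_t(\varphi)$ for every request $\varphi$ of order at most $3c$. For $t=0$, the entry is $\varphi$ extended by blanks. Suppose that the table is known for some $t<n$.

First, for each request $\varphi$ of order $3c+1$, apply Lemma~\ref{lem:bipartite} to $\varphi$, $t$ and every pair of table entries, and keep the heaviest result. Every result is a $t$-extension of $\varphi$. By Lemma~\ref{lem:two}, one of them is $\opt_t(\varphi)$. So we now know $\opt_t$ for all requests of order at most $3c+1$.

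Next, let $\varphi$ be a request of order at most $3c$. If $v_{t+1}$ lies in its domain, then $\opt_{t+1}(\varphi)=\opt_t(\varphi)$. Otherwise, $\opt_{t+1}(\varphi)$ is the heaviest of the labelings $\opt_t(\varphi')$, where $\varphi'$ ranges over the requests obtained from $\varphi$ by giving $v_{t+1}$ a label, possibly blank. This yields the table for $t+1$.

The output is $\opt_n(\varphi)$ for the empty request $\varphi$. There are at most $(M+1)^{3c+1}$ requests of order at most $3c+1$, so the running time is $M^{O(c)}$. The branch decomposition was used only in the proof of Lemma~\ref{lem:two}, and never by the algorithm.
\end{proof}

\section{Guards from covers}\label{sec:guards}

It remains to find small guards across cuts of small mim-value.

\begin{proof}[Proof of Theorem~\ref{thm:guards}]
Let $(A,B)$ be a cut of mim-value at most $k$, and let $Z$ be a valid labeling. It is enough to prove the two statements below.

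\sta{\label{st:uniform}If the problem is $q$-uniform, then $Z$ has a guard of size at most $2qk$ across $(A,B)$.}

For each $i\in [q]$ and each side of the cut, use Lemma~\ref{lem:cover} to choose a cover of the set of vertices on that side to which $Z$ gives the label $i$. Let $S$ be the union of these $2q$ covers, and let $X$ be a valid labeling that agrees with $Z$ on $S$.

Suppose that $X(u)$ and $Z(v)$ form a forbidden pair for some crossing edge $uv$. Then $u$ has a neighbor $v'\in S$ with $Z(v')=Z(v)$. Since $X(v')=Z(v')$ and the forbidden pairs are the same on all edges, $X$ has a forbidden pair on $uv'$. This contradicts the validity of $X$, and \eqref{st:uniform} follows.

\sta{\label{st:sparse}If the problem is $d$-sparse, then $Z$ has a guard of size at most $2(d+1)^2k$ across $(A,B)$.}

Let $Y$ be the set of vertices of $A$ that are not blank in $Z$. For $i=1,\ldots,d+1$, let $C_i$ be a cover of $Y\setminus (C_1\cup\cdots\cup C_{i-1})$. Do the same on the side $B$, and let $C$ be the union of all $2(d+1)$ covers. Let $S$ consist of $C$ and all vertices named by the labels that $Z$ gives to members of $C$. Then $|S|\leq (d+1)|C|\leq 2(d+1)^2k$.

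Let $X$ be a valid labeling that agrees with $Z$ on $S$, and suppose that $X(u)$ and $Z(v)$ form a forbidden pair for some crossing edge $uv$. By symmetry, we may assume that $v\in A$. Neither label is blank, so $v\in Y$. Since $Z$ is valid, $u\notin S$. Since $X$ is valid, $v\notin S$.

Thus $v\in Y\setminus C$, and so $u$ has a neighbor in each of the disjoint sets $C_1,\ldots,C_{d+1}$. The label $X(u)$ names at most $d$ vertices, so it fails to name one of these neighbors, say $v'$. The label $X(v')=Z(v')$ is not blank, and it does not name $u$, because $u\notin S$. Hence $X$ has a forbidden pair on the edge $uv'$, a contradiction. This establishes \eqref{st:sparse}, and with it Theorem~\ref{thm:guards}.
\end{proof}

\end{document}
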